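\documentclass[a4paper,11pt,oneside]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,xcolor}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=darkgray]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\aL}{\mathfrak{a}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\lL}{\mathfrak{l}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Lmod}{\mathcal{L}_{\mathrm{mod}}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathbf{SL}}
\newcommand{\Sp}{\mathbf{Sp}}
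\newcommand{\Lev}[1]{(\textcolor{blue}{Level~#1})}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\codim}{codim}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\theoremstyle{definition}
\newtheorem{exmp}{Example}
\theoremstyle{remark}
\newtheorem{req}{Remark}

\title{\textbf{Intertwining operators and the $L^p$-cohomology of Riemannian symmetric spaces of non-compact type}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $L^2$-cohomology of a symmetric space $X=G/K$ of non-compact type was computed by Borel, while for $p\neq 2$ only special spaces and special degrees have been understood.
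We determine the reduced $L^p$-cohomology of every such $X$, in every degree, for all $p$ outside an explicit finite set.
For $p>2$, its Harish-Chandra module is the local cohomology of the flag variety of $\g_\C$ along an explicit union of $K_\C$-orbits.
We also answer Gromov's questions on the unreduced $L^p$-cohomology for all $1<p<\infty$: it vanishes below the rank, it is Hausdorff in the degree equal to the rank, and we find the exact range of $p$ for which it is non-zero there.
For $G=\SL(m,\R)$, $m\geq 3$, this range is $p>m-1$.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $X=G/K$ be a Riemannian symmetric space of non-compact type, of dimension $n$ and rank $r$.
For $1<p<\infty$, the differential forms $\omega$ with $\omega,d\omega\in L^p$ form a complex.
We write $H^k_p(X)$ for its cohomology and $\Hb^k_p(X)$ for the reduced cohomology, i.e.\ the largest Hausdorff quotient.
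Gromov \cite[Sect.~8]{Gromov} raised the problem of computing these spaces.
He asked in particular whether $H^k_p(X)$ vanishes for $k<r$, and whether $H^r_p(X)$ is Hausdorff and, for some $p$, non-zero.

The case $p=2$ is due to Borel \cite{Borel}.
Pansu treated degree one \cite{Pansu1} (see also Cornulier and Tessera \cite{CT}) and the real hyperbolic spaces \cite{Pansu2}.
Bourdon and R\'emy proved vanishing in certain ranges of $(k,p)$ \cite{BR1} and non-vanishing for $k=r$ and large $p$ \cite{BR2}.
In \cite{BR3} they deal with complex hyperbolic spaces, following Pansu, and with degree two for $\SL(3,\R)$.
L\'opez Neumann \cite{LN} obtained vanishing in degree two for most groups of rank at least three.
For vanishing below the rank with unitary coefficients, see \cite[Chap.~V]{BW} and \cite{BS}.
We know of no earlier description of $\Hb^k_p(X)$, $p\neq2$, for general $X$ and $k$.

Our result has a parallel in the work of Olbrich and Palmirotta \cite{OP} on Delorme's Paley-Wiener theorem \cite{Delorme}.
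They show, for $\SL(2,\R)$ and $\SL(2,\C)$, that very few intertwining maps control the sections of a homogeneous vector bundle.
Besides the Knapp-Stein operators, one only needs the embeddings of discrete series and the Zelobenko operators, which link a series of representations to those with longer minimal $K$-types.
Their method is to fix a second $K$-type, which they call \Lev{3}, and to prove a sufficiency criterion by removing one series at a time.
Similar operators appear for $L^p$-forms.
The linking operators form a complex, and cutting this complex off at a place depending on $p$ gives the $L^p$-cohomology.
The Paley-Wiener theorem itself concerns compact supports and is not used in our proofs.
Its place is taken by Prop.~\ref{prop:layer}, which adapts an argument of Franke \cite{Franke} and Borel-Casselman \cite{BC} for arithmetic quotients.

After the preparations of Section~\ref{sect:prep}, we prove the criterion in Section~\ref{sect:crit} (Thm.~\ref{thm:crit}).
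In Section~\ref{sect:flag}, we apply it to all $G$ and obtain our main result (Thm.~\ref{thm:main}): for $p>2$ outside a finite set,
$$
\Hb^k_p(X)_K\;\cong\; H^k_{Z_p}(\BB,\OO_\BB)\qquad\text{for all }k.
$$
Here $\BB$ is the flag variety of $\g_\C$, and $Z_p\subset\BB$ is a union of $K_\C$-orbits selected by $r$ linear inequalities (Def.~\ref{def:Z}).
Duality covers $p<2$.
In Section~\ref{sect:Gromov}, we remove the $K$-finiteness in low degrees and answer Gromov's questions for every $p$, with the exact range of non-vanishing (Thms.~\ref{thm:low} \&~\ref{thm:Gromov}).
Section~\ref{sect:ex} contains the examples $\Sp(m,1)$ and $\SL(m,\R)$.
What remains open is stated in Remark~\ref{req:open}.

\section{$L^p$-forms and matrix coefficients}\label{sect:prep}
We take $G$ connected, linear and semi-simple, without compact factors.
Let $\g=\kk\oplus\pp$ be the Cartan decomposition, $\theta$ the Cartan involution and $G=KAN$ an Iwasawa decomposition.
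Let $\alpha_1,\dots,\alpha_r$ be the simple roots of $(\g,\aL)$ and $E_1,\dots,E_r\in\aL$ the dual basis.
With $\rho$ the half sum of the positive roots, counted with multiplicities, we set
$$
h_j:=2\rho(E_j)\in\mathbb{N},\qquad \beta:=\alpha_1+\dots+\alpha_r .
$$
Let $L_j$ be the centralizer of $E_j$ in $G$, $K_j:=K\cap L_j$, and $Q_j=L_jN_j$ the corresponding standard maximal parabolic subgroup.
We denote by $\mu:G\to\overline{\aL^+}$ the Cartan projection, by $l$ and $r$ (with a subscript) the left and right regular actions, and by $p'$ the exponent conjugate to $p$.

\begin{defn}[Exceptional exponents]
An exponent $p\in(1,\infty)$ is exceptional if $h_j/p\in\Z$ for some $j$.
\end{defn}

\noindent
There are finitely many exceptional exponents, and their set is stable under $p\mapsto p'$.\\

\noindent
\textbf{Forms in \Lev{2} and \Lev{3}.}
We view $k$-forms as elements of $[C^\infty(G)\otimes\Lambda^k\pp^*]^K$, where $K$ acts from the right.
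As in \cite{OP}, \Lev{2} refers to arbitrary sections and \Lev{3} to those which are also $K$-finite from the left.
The space $\Hb^k_p(X)$ is a Banach representation of $G$, and its dual is $\Hb^{n-k}_{p'}(X)$ \cite{GT}.
We write $\Hb^k_p(X)_K$ for the dense subspace of $K$-finite vectors.

\begin{defn}[Weighted spaces in \Lev{3}]
For $\eta\in\aL^*$, let $\LL_{p,\eta}$ be the space of smooth $K\times K$-finite functions $f$ on $G$ such that
$$e^{-\eta\circ\mu}\,r_uf\in L^p(G)\qquad\text{for all }u\in\mathcal U(\g).$$
We set $\LL_p:=\LL_{p,0}$ and $\Lmod:=\bigcup_{N\geq0}\LL_{p,N\beta}$.
For each of these spaces $\LL$, we denote by $\LL^\bullet:=[\LL\otimes\Lambda^\bullet\pp^*]^K$ the corresponding subcomplex of the de Rham complex.
\end{defn}

\noindent
By Sobolev's inequality, $f\in\Lmod$ means that all $r_uf$ are $O(e^{N\beta\circ\mu})$ for one and the same $N$.

The spaces $\LL_{p,\eta}$ are also stable under left derivatives.
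Indeed, let $Y\in\g$ and $g=k_1ak_2$ with $a\in\exp\overline{\aL^+}$.
Decompose $Y=Y'+Y''$ along $\g=\kk\oplus\Ad(k_1)(\aL\oplus\nn)$. Then
\begin{equation}\label{eq:left}
l_Yf(g)=l_{Y'}f(g)-r_{\Ad(g)^{-1}Y''}f(g),
\end{equation}
and both $Y'$ and $\Ad(g)^{-1}Y''$ are bounded independently of $g$.
Unless we say otherwise, $\LL_{p,\eta}$ is regarded as a $(\g,K)$-module under the \emph{left} action.

\begin{lem}[Smoothing]\label{lem:smooth}
There are $G$-invariant operators $S$ and $T$ on forms, of degrees $0$ and $-1$, such that
$$dS=Sd,\qquad 1-S=dT+Td.$$
Both are convolutions with compactly supported kernels. The kernel of $S$ is smooth and that of $T$ is integrable.
\end{lem}

\begin{proof}
Let $\Delta$ be the Hodge Laplacian.
Choose an entire function $\psi$ with $\psi(0)=1$ such that $\psi(\lambda^2)$ is the Fourier transform of a function in $C_c^\infty(\R)$.
Put $\psi_1(z):=(1-\psi(z))/z$, $S:=\psi(\Delta)$ and $T:=d^*\psi_1(\Delta)$.
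The kernels have compact support by finite propagation speed, and that of $S$ is smooth.
Since $\psi_1(\Delta)$ is a parametrix of $\Delta$, the operator $T$ is pseudodifferential of order $-1$.
\end{proof}

\noindent
Hence $S$ and $T$ preserve all the complexes above.
Moreover, for each $K$-type $\gamma$, the isotypic component $\LL_p^\bullet(\gamma)$ has the same cohomology as the $\gamma$-isotypic component of the complex which defines $H^*_p(X)$.\\

\noindent
\textbf{Decay of matrix coefficients.}
Let $\MM$ be the category of $(\g,K)$-modules of finite length whose composition factors have the infinitesimal character of the trivial representation $\C$.
Matrix coefficients are always taken between $K$-finite vectors.
We recall the following facts.

\begin{thm}[Exponents, \cite{CO}, \cite{Milicic}, \cite{CM}, \cite{HS}]\label{thm:exp}
Let $0\neq V\in\MM$.
\begin{itemize}
\item[(a)] On each $H_b(\nn_j,V)$, the element $E_j$ has a minimal polynomial with integer roots.
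None of these roots is smaller than the least root $e_j(V)$ occurring for $b=0$.
\item[(b)] The following are equivalent:
\begin{itemize}
\item[(i)] the matrix coefficients of $V$ lie in $L^p(G)$,
\item[(ii)] they are $o(e^{-2\rho\circ\mu/p})$ at infinity,
\item[(iii)] $e_j(V)>h_j/p$ for all $j$. \qed
\end{itemize}
\end{itemize}
\end{thm}

\noindent
We denote by $\MM_p\subset\MM$ the modules satisfying (i).
It is closed under subquotients by (i) and under extensions by (iii).

Let $a(g)$ be the $A$-component of $g\in KAN$, and consider the spherical function
$$\varphi_p(g):=\int_K a(g^{-1}k)^{-2\rho/p}\,dk .$$
Recall that $\varphi_p=\varphi_{p'}$, that $\varphi_p\leq C_p\,e^{-2\rho\circ\mu/p}$ for $p>2$, and that $\varphi_2\leq C(1+\|\mu\|)^Ne^{-\rho\circ\mu}$.
In particular,
\begin{equation}\label{eq:phi}
\varphi_q\in L^p(G)\qquad\text{for }p'<q<p.
\end{equation}
By Herz \cite{Herz}, convolution with a $K$-bi-invariant function $\kappa\geq0$ has norm at most $\int_G\kappa\varphi_q$ on $L^q(X)$.
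His argument also gives the next lemma.

\begin{lem}\label{lem:Herz}
Let $p>2$. If $\Hb^k_p(X)_K$ belongs to $\MM$, then it belongs to $\MM_p$.
\end{lem}

\begin{proof}
By the Hahn-Banach theorem and projection onto $K$-types, each matrix coefficient is a finite sum of functions $\langle l_gf,f'\rangle$ with $f\in L^p(G)$ and $f'\in L^{p'}(G)$ left $K$-finite.
We may replace $f$ by its majorant $\sup_{k\in K}|l_kf|\in L^p(G)$, and likewise $f'$.
So let both be left $K$-invariant.
Write $dx=dk\,ds$, where $ds$ is a right Haar measure on $AN$.
H\"older's inequality on $AN$ yields
$$|\langle l_gf,f'\rangle|\leq\|f\|_p\|f'\|_{p'}\,\varphi_p(g).$$
Approximating $f$ and $f'$ by compactly supported left $K$-invariant functions, we see that $\langle l_gf,f'\rangle=o(\varphi_p(g))$.
Now apply Thm.~\ref{thm:exp}(b).
\end{proof}

\noindent
\textbf{Poisson transforms.}
By a \emph{resolution} we mean a finite exact sequence
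$$0\longrightarrow\C\longrightarrow C^0\stackrel{\partial}{\longrightarrow}C^1\stackrel{\partial}{\longrightarrow}\cdots$$
in $\MM$. For hyperbolic spaces, chain maps of the following kind were constructed explicitly in \cite{Gaillard} and \cite{CHJ}.

\begin{lem}\label{lem:Poisson}
For every resolution, there is a quasi-isomorphism $\PP:C^\bullet\to\Lmod^\bullet$ of complexes of $(\g,K)$-modules.
It maps each submodule of $C^k$ belonging to $\MM_p$ into $\LL^k_p$.
\end{lem}

\begin{proof}
For $V\in\MM$, evaluation at the origin gives Frobenius reciprocity
$$\Hom_{\g,K}(V,\Lmod^k)\cong\Hom_K(V,\Lambda^k\pp_\C^*).$$
The components of the forms in the image of such a homomorphism, and their derivatives, are matrix coefficients of $V$.
This proves the last assertion.
It also shows that the left hand side is exact in $V$.

We can therefore extend the inclusion of the constants to $\PP^0:C^0\to\Lmod^0$.
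If $\PP^{k-1}$ has been constructed, then $d\circ\PP^{k-1}$ vanishes on $\ker\partial$.
It factors through $\partial C^{k-1}\subset C^k$, and we extend it to $\PP^k$.

It remains to check that $\Lmod^\bullet$ is exact in positive degrees.
Let $\omega\in\Lmod^k$ be closed, $k>0$.
Integration along the geodesics issuing from the origin $o$ gives a smooth $K$-finite primitive $\xi$.
Since the curvature is non-positive, $|\xi(x)|\leq C\,\mathrm{dist}(o,x)\sup_{[o,x]}|\omega|$.
Thus $S\xi\in\Lmod^{k-1}$, and $\omega=d(S\xi+T\omega)$.
\end{proof}

\section{Sufficient intertwining operators for $L^p$-cohomology}\label{sect:crit}
Let $F$ be an $(\lL_j,K_j)$-module, not necessarily admissible, and let $\nn_j$ act on it by zero.
We denote by $\Ind_jF$ the induced $(\g,K)$-module, \emph{without} $\rho$-shift.
Induction is right adjoint to the restriction from $(\g,K)$ to $(\qq_j,K_j)$.
As a $K$-module, $\Ind_jF=\Ind_{K_j}^KF$, so induction is exact \cite[Chap.~XI]{KV}.

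The following criterion says when a finite list of intertwining operators computes the $L^p$-cohomology.

\begin{thm}[Criterion in \Lev{3}]\label{thm:crit}
Let $p>2$ be non-exceptional. Let $C^\bullet$ be a resolution and $C^\bullet_p\subset C^\bullet$ a subcomplex such that, for all $k$:
\begin{itemize}
\item[(C.a)] $C^k_p\in\MM_p$,
\item[(C.b)] $C^k/C^k_p$ is a direct sum of modules $\Ind_jF$, where $E_j$ acts on $F$ by a real scalar $\leq h_j/p$. Here $j$ may depend on the summand.
\end{itemize}
Then $\PP$ induces isomorphisms $H^k(C_p^\bullet)\cong\Hb^k_p(X)_K$.
\end{thm}

The proof needs three preparatory results. The first is a variant of a standard argument, compare \cite[Chap.~III]{BW}.

\begin{lem}\label{lem:ext}
Let $0\neq V\in\MM$. Assume that $E_j-c$ is bijective on $F$ for every integer $c\geq e_j(V)$. Then
$$\Ext^i_{\g,K}(V,\Ind_jF)=0\qquad\text{for all }i\geq0.$$
\end{lem}

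\begin{proof}
By adjunction, the group in question is $\Ext^i_{\qq_j,K_j}(V,F)$.
It is the limit of the Hochschild-Serre spectral sequence with terms $\Ext^a_{\lL_j,K_j}(H_b(\nn_j,V),F)$.
The element $E_j$ is central in $\lL_j$ and fixed by $K_j$, so it acts on these terms in the same way through both arguments.
By Thm.~\ref{thm:exp}(a), some polynomial in $E_j$ kills the first argument and is bijective on the second.
\end{proof}

Next, we show that a small change of the weight adds exactly one induced module, whose parameter is confined to a narrow strip.

\begin{prop}[One layer]\label{prop:layer}
Let $1<p<\infty$, $\eta\in\aL^*$, $0<\delta\leq1$ and $c_0:=h_j/p-\eta(E_j)$. Then
$$\LL_{p,\eta}/\LL_{p,\eta-\delta\alpha_j}\cong\Ind_jF,$$
where $E_j-c$ is bijective on $F$ for all real $c\notin[c_0,c_0+\delta]$.
\end{prop}

\begin{proof}
Put $\eta':=\eta-\delta\alpha_j$ and $\overline\nn_j:=\theta\nn_j$.

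\emph{Step 1: Coordinates at infinity.}
Consider the open sets
$$G':=\{g\in G\;|\;\alpha_j(\mu(g))>1\},\qquad L':=K_j\exp\{Y\in\overline{\aL^+}\;|\;\alpha_j(Y)>1\}K_j\subset L_j.$$
For $x\in L'$, put $t(x):=\alpha_j(\mu(x))$. Then
\begin{equation}\label{eq:norm}
\|\Ad(x)|_{\overline\nn_j}\|=\|\Ad(x)^{-1}|_{\nn_j}\|=e^{-t(x)}.
\end{equation}
The multiplication map $\pi:K\times L'\times K\to G'$ is onto.
Its fibres are the $K_j\times K_j$-orbits, because the centralizer in $K$ of each $Y$ as above lies in $K_j$.
By the integration formula for the Cartan decomposition, the Haar measure on $G'$ is comparable to the image of $J(x)\,dk_1\,dx\,dk_2$, where $J(x):=|\det\Ad(x)|_{\nn_j}|$.

For $Y\in\overline\nn_j$, write $Y^\sharp:=Y+\theta Y\in\kk$, and let $b(x):=\Ad(\theta(x)^{-1}x)|_{\overline\nn_j}$.
Then $\|b(x)\|\leq e^{-2}$ and
$$
(1-b(x))Y=\Ad(x)^{-1}\big(\Ad(x)Y\big)^\sharp-\big(b(x)Y\big)^\sharp .
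$$
We have $\g=\kk+\lL_j+\overline\nn_j$.
So this identity lifts every left invariant vector field on $G'$ to a combination of left invariant vector fields on $K\times L'\times K$.
The coefficients are smooth functions of $k_2$ and of the matrix $\Ad(x)|_{\overline\nn_j}$.
By \eqref{eq:norm}, they are bounded together with all their left invariant derivatives.
In particular, $\pi$ is a submersion.

Conversely, differentiation by $Y\in\lL_j$ in the variable $x$ corresponds to $r_{\Ad(k_2)^{-1}Y}$.
Derivatives in $k_1$ and $k_2$ only move a $K\times K$-finite function within the finite-dimensional span of its translates.
We conclude that a $K\times K$-finite function $f$ on $G'$ satisfies the conditions defining $\LL_{p,\eta}$ over $G'$ if and only if
\begin{equation}\label{eq:cond}
\int_{L'\times K}\big|e^{-\eta(\mu(x))}\,r_v\phi(x,k)\big|^pJ(x)\,dx\,dk<\infty\qquad\text{for all }v\in\mathcal U(\lL_j)
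\end{equation}
holds for each of the functions $\phi(x,k)=f(k_1xk)$, $k_1\in K$. Here $r_v$ acts on $x$.

We also fix a cut-off $\chi(x):=\chi_0(\|\Ad(x)|_{\overline\nn_j}\|^2_{HS})$, where $\chi_0$ is smooth, equal to $1$ near $0$ and zero on $[e^{-4},\infty)$.
It is $K_j$-bi-invariant and has bounded derivatives.
It vanishes for $t\leq2$ and equals $1$ for large $t$.

\emph{Step 2: The induced module.}
Let $F_\eta$ be the space of smooth functions $\phi$ on $L'\times K$ which satisfy \eqref{eq:cond} and $\phi(xk',k)=\phi(x,k'k)$ for $k'\in K_j$, and which are finite under $K_j$ from the left and $K$ from the right.
By the analogue of \eqref{eq:left} for $L_j$, it is an $(\lL_j,K_j)$-module under the left action.
Put $F:=F_\eta/F_{\eta'}$.

Restriction to $L'K$ defines an $(\lL_j,K_j)$-map $\LL_{p,\eta}\to F$.
For $Y\in\nn_j$, we have
$$l_Yf(xk)=-r_{\Ad(xk)^{-1}Y}f(xk),$$
and the same holds with $r_uf$ in place of $f$.
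By \eqref{eq:norm} and $\delta\leq1$, the restriction of $l_Yf$ lies in $F_{\eta'}$.
So our map is a $(\qq_j,K_j)$-map, and we obtain a $(\g,K)$-map
$$\LL_{p,\eta}\longrightarrow\Ind_jF=\Ind_{K_j}^KF_\eta\big/\Ind_{K_j}^KF_{\eta'},\qquad f\mapsto f\circ\pi.$$
By Step 1, $\Ind_{K_j}^KF_\eta$ is the space of smooth $K\times K$-finite functions on $G'$ satisfying the conditions for the weight $\eta$, and similarly for $\eta'$.
The two weights are comparable wherever $\alpha_j\circ\mu$ is bounded.
Hence the kernel of our map is $\LL_{p,\eta'}$.
For the same reason, multiplication by $\chi$ does not change a class in $\Ind_jF$.
After this multiplication we can extend by zero to $G$, so the map is onto.

\emph{Step 3: The action of $E_j$.}
Put $\tau_s\phi(x,k):=\phi(\exp(sE_j)x,k)$, so that $E_j$ acts by $-\frac{d}{ds}\tau_s|_{s=0}$.
The operators $\tau_s$ commute with all $r_v$.
Translation by $\exp(sE_j)$ adds $sE_j$ to $\mu(x)$ and multiplies $J$ by $e^{sh_j}$.
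For $s\geq0$, the operator $\tau_s$ therefore has norm at most $e^{-sc_0}$ for each seminorm of $F_\eta$, and at most $e^{-s(c_0+\delta)}$ for each seminorm of $F_{\eta'}$.
If $c<c_0$, then $\int_0^\infty e^{cs}\tau_s\,ds$ is inverse to $E_j-c$ on both spaces, hence on $F$.

If $c>c_0+\delta$, we replace $F_\eta$ and $F_{\eta'}$ by their subspaces of functions supported in $\{t\geq2\}$.
Using $\chi$, we see that the quotient is still $F$.
After extension by zero, $\tau_{-s}$ acts on these subspaces with norms $e^{sc_0}$ and $e^{s(c_0+\delta)}$.
Now $-\int_0^\infty e^{-cs}\tau_{-s}\,ds$ is inverse to $E_j-c$ on both.
\end{proof}

\begin{prop}[Finiteness]\label{prop:finite}
Let $p\in(1,\infty)$ be non-exceptional. Then $H^k(\LL_p^\bullet)=\Hb^k_p(X)_K$, and this module belongs to $\MM$.
\end{prop}

\begin{proof}
Choose $\delta>0$ such that no interval $[h_j/p,h_j/p+\delta]$ contains an integer.
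Lowering the weight successively by $\delta\alpha_1,\dots,\delta\alpha_r$, we filter $\mathcal Q:=\LL_p/\LL_{p,-\delta\beta}$ by $r$ layers.
The $j$-th layer has $c_0=h_j/p$.
Prop.~\ref{prop:layer} and Lem.~\ref{lem:ext} give $\Ext^*_{\g,K}(\C,\mathcal Q)=0$.

The inversion $g\mapsto g^{-1}$ preserves $\beta\circ\mu$.
By \eqref{eq:left}, it therefore acts on $\mathcal Q$, and it exchanges the left and right actions.
So the $(\g,K)$-cohomology of $\mathcal Q$ vanishes for the right action too.
In other words, the inclusion $\iota:\LL^\bullet_{p,-\delta\beta}\to\LL^\bullet_p$ is a quasi-isomorphism.
By Lem.~\ref{lem:smooth}, so is $S\circ\iota$.

Fix a $K$-type $\gamma$. The $\gamma$-isotypic components of both complexes are Fr\'echet spaces.
The weight $e^{\delta\beta\circ\mu}$ tends to infinity.
By Rellich's lemma, $\iota$ maps a neighbourhood of zero to a relatively compact subset of $L^p$.
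Hence $S\circ\iota$ is a compact operator on these components.
By Schwartz's theorem on compact perturbations of surjections \cite{Schwartz}, $H^k(\LL^\bullet_p(\gamma))$ is finite-dimensional.
The exact $L^p$-forms of type $\gamma$ thus have finite codimension among the closed ones, and so they form a closed subspace.
This proves $H^k(\LL_p^\bullet)=\Hb^k_p(X)_K$ and shows that this module is admissible.

The left and right actions of the centre of $\mathcal U(\g)$ agree up to the antipode.
By Wigner's lemma \cite[Chap.~I]{BW}, the centre acts on $H^k(\LL_p^\bullet)$ as it does on $\C$.
An admissible module with an infinitesimal character has finite length.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:crit}]
Call a $(\g,K)$-module $U$ \emph{negligible} if $\Ext^i_{\g,K}(V,U)=0$ for all $i\geq0$ and all $V\in\MM_p$.
This property passes to extensions and direct summands.
It also passes to increasing unions, since $V$ has a projective resolution by finitely generated modules.
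By (C.b), Thm.~\ref{thm:exp}(b) and Lem.~\ref{lem:ext}, each $C^k/C^k_p$ is negligible.

We exhaust $\Lmod/\LL_p$ one layer at a time.
If $\eta$ is a sum of simple roots, then the interval which Prop.~\ref{prop:layer} attaches to $\LL_{p,\eta+\alpha_j}/\LL_{p,\eta}$ lies in $(-\infty,h_j/p]$.
So this layer is negligible, again by Lem.~\ref{lem:ext}.
By induction, $\Lmod/\LL_p$ is negligible, and so are the modules $\Lmod^k/\LL_p^k$.

By (C.a) and Lem.~\ref{lem:Poisson}, we have chain maps
$$\PP':C_p^\bullet\longrightarrow\LL_p^\bullet,\qquad \PP'':C^\bullet/C^\bullet_p\longrightarrow\Lmod^\bullet/\LL_p^\bullet.$$
Since $\PP$ is a quasi-isomorphism, their mapping cones have the same cohomology up to a shift.
The cohomology of the cone of $\PP'$ lies in $\MM_p$, by (C.a), Prop.~\ref{prop:finite} and Lem.~\ref{lem:Herz}.
The cone $D^\bullet$ of $\PP''$ is a bounded complex of negligible modules.
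Hence its hyper-Ext groups $\Ext^i_{\g,K}(V,D^\bullet)$ vanish for all $V\in\MM_p$.

Suppose that $D^\bullet$ is not exact, and let $V=H^i(D^\bullet)\in\MM_p$ be its lowest non-zero cohomology.
Then $\Ext^i_{\g,K}(V,D^\bullet)=\Hom_{\g,K}(V,V)\neq0$, a contradiction.
Thus $\PP'$ is a quasi-isomorphism, and Prop.~\ref{prop:finite} finishes the proof.
\end{proof}

\section{The general case: orbits on the flag variety}\label{sect:flag}
Let $\BB$ be the variety of Borel subalgebras of $\g_\C$, and $\OO_\BB$ its sheaf of regular functions.
The group $K_\C$ has finitely many orbits $O$ on $\BB$.
We denote their codimensions by $c(O)$.

Each $\bb\in O$ contains a $\theta$-stable Cartan subalgebra.
Let $\rho_\bb$ be the half sum of its roots in $\bb$.
We identify $\g_\C$ with its dual by the Killing form.
Then $\frac12(\rho_\bb-\theta\rho_\bb)\in\pp_\C$ is $K_\C$-conjugate to a unique dominant element $\nu_O\in\aL^*$, which depends only on $O$.

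\begin{defn}[The set $Z_p$]\label{def:Z}
For an orbit $O$ and for $p>2$, we set
$$\eps(O):=\max_{1\leq j\leq r}\frac{\nu_O(E_j)}{\rho(E_j)},\qquad Z_p:=\bigcup_{\eps(O)<1-\frac2p}O.$$
\end{defn}

\noindent
The closed orbits have $\nu_O=0$, so $Z_p$ is never empty.
Consider the local cohomology modules
$$I_O:=H^{c(O)}_O(\BB,\OO_\BB).$$
They are the standard modules of Beilinson and Bernstein.
We recall their properties: for (a) see \cite{BB}, \cite{HMSW}, for (b) see \cite{Kempf}, \cite{Johnson}, and for (c), (d) see \cite{HMSW}, \cite{Chang}, \cite[Chap.~6]{Vogan}, \cite[Chap.~IV]{BW}.
Let $w_0$ be the longest element of the Weyl group of $(\g,\aL)$.

\begin{thm}[Structure of the standard modules]\label{thm:std}
\noindent
\begin{itemize}
\item[(a)] The inclusions $O\hookrightarrow\BB$ are affine morphisms.
Taking global sections is exact and faithful on $\mathcal D_\BB$-modules.
Each $I_O$ belongs to $\MM$ and is killed by the Casimir operator.
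\item[(b)] The Cousin complex $C^k:=\bigoplus_{c(O)=k}I_O$ is a resolution of $\C$.
If $Z$ is a closed union of orbits, then the summands with $O\subset Z$ form a subcomplex with cohomology $H^*_Z(\BB,\OO_\BB)$.
\item[(c)] $I_O$ is obtained by normalized induction from a representation $\sigma\otimes e^{-\nu}$ of a standard parabolic subgroup $P=M_PA_PN_P$.
Here $\sigma$ belongs to the discrete series of $M_P$, and $\nu\in\aL_P^*$ is one of $\nu_O$, $-w_0\nu_O$.
The matrix coefficients of $I_O$ are $O(e^{\eps(O)\rho\circ\mu}\varphi_2)$.
\item[(d)] $I_O$ has a unique irreducible submodule $J_O$.
If $O'\neq O$ and $J_{O'}$ is a composition factor of $I_O$, then $\|\nu_{O'}\|<\|\nu_O\|$. \qed
\end{itemize}
\end{thm}

\noindent
The minimal $K$-types of $I_O$ have squared length $\|\rho_\bb\|^2-\|\nu_O\|^2$ in Vogan's $\lambda$-norm.
So (d) is the ordering by lengths of minimal $K$-types on which the inductions in \cite{Delorme} and \cite{OP} rest.

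\begin{thm}[Reduced $L^p$-cohomology]\label{thm:main}
Let $p>2$ be non-exceptional. Then $Z_p$ is Zariski closed, and for all $k$ there is an isomorphism of $(\g,K)$-modules
$$\Hb^k_p(X)_K\cong H^k_{Z_p}(\BB,\OO_\BB).$$
The right hand side is the cohomology of the complex of intertwining operators
\begin{equation}\label{eq:Cp}
C^k_p:=\bigoplus_{O\subset Z_p,\;c(O)=k}I_O .
\end{equation}
The module $\Hb^{n-k}_{p'}(X)_K$ is its contragredient.
\end{thm}

We first verify the hypotheses of Thm.~\ref{thm:crit}. Here $p$ is allowed to be exceptional.

\begin{prop}\label{prop:orbits}
Let $p>2$.
\begin{itemize}
\item[(a)] If $O\subset Z_p$, then $I_O\in\MM_p$.
\item[(b)] If $O\not\subset Z_p$, then $I_O\cong\Ind_jF$ for some $j$, where $E_j$ acts on $F$ by a scalar $\leq h_j/p$.
In particular, $\Hom_{\g,K}(V,I_O)=0$ for all $V\in\MM_p$.
\item[(c)] $Z_p$ is closed. If $O'\subset\overline O\setminus O$, then $\|\nu_{O'}\|<\|\nu_O\|$.
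\end{itemize}
\end{prop}

\begin{proof}
Assertion (a) follows from the estimate in Thm.~\ref{thm:std}(c), since $1-\eps(O)>2/p$.

For (b), put $\eps:=1-2/p>0$, and let $P$ and $\nu$ be as in Thm.~\ref{thm:std}(c).
Since $-w_0$ fixes $\rho$ and permutes the $E_j$, we have $\eps(O)=\max_j\nu(E_j)/\rho(E_j)$.
Suppose that $\nu(E_j)<\eps\rho(E_j)$ for all $j$ with $P\subset Q_j$.
For any other index $i$, write $E_i=E'+E''$ with $E'\in\aL_P$ and $E''\perp\aL_P$.
Then $E'$ is a non-negative combination of the $E_j$ with $P\subset Q_j$, and $E''$ is a fundamental coweight of $M_P$, so that $\rho(E'')>0$.
Hence
$$\nu(E_i)=\nu(E')\leq\eps\rho(E')<\eps\rho(E_i).$$
This gives $O\subset Z_p$, contrary to our assumption.
So there is $Q_j\supset P$ with $\nu(E_j)\geq\eps\rho(E_j)$.
By induction in stages, $I_O\cong\Ind_jF$, where $E_j$ acts by $(\rho-\nu)(E_j)\leq h_j/p$.
The last claim of (b) follows from Lem.~\ref{lem:ext}.

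Concerning (c), the boundary $\overline O\setminus O$ has pure codimension one in $\overline O$, by Thm.~\ref{thm:std}(a).
By induction on the dimension, it suffices to consider orbits $O'\subset\overline O$ with $c(O')=c(O)+1$.
We claim that the component $I_O\to I_{O'}$ of $\partial$ is non-zero.
It comes from a map of $\mathcal D_\BB$-modules.
At the generic point of $O'$, the cokernel of this map is the stalk of $\mathcal H^{c(O)+1}_{\overline O}(\OO_\BB)$.
The local ring there is regular of dimension $c(O)+1$, and $\overline O$ defines a curve in its spectrum.
So the stalk vanishes by the Hartshorne-Lichtenbaum theorem \cite[Thm.~3.1]{Hartshorne}, and the claim follows from Thm.~\ref{thm:std}(a).

If $O\subset Z_p$, then (a) and (b) now force $O'\subset Z_p$.
Moreover, $J_{O'}$ is a composition factor of $I_O$, so Thm.~\ref{thm:std}(d) applies.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:main}]
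By Prop.~\ref{prop:orbits}(c) and Thm.~\ref{thm:std}(b), the modules \eqref{eq:Cp} form a subcomplex of a resolution, with cohomology $H^*_{Z_p}(\BB,\OO_\BB)$.
Parts (a) and (b) of Prop.~\ref{prop:orbits} are the conditions (C.a) and (C.b).
So Thm.~\ref{thm:crit} applies. The last assertion follows by duality.
\end{proof}

\begin{cor}\label{cor:degrees}
Let $p>2$ be non-exceptional.
\begin{itemize}
\item[(a)] $\Hb^k_p(X)=0$ unless $\codim Z_p\leq k\leq\frac12(n-\mathrm{rk}\,\g_\C+\mathrm{rk}\,\kk_\C)$.
\item[(b)] If $Z_p$ has an irreducible component of codimension $k$, then $\Hb^k_p(X)\neq0$.
\item[(c)] Every $K$-finite class contains a form $\omega$ with $d\omega=0$ and $\Delta\omega=0$.
\item[(d)] $Z_p$, and hence $\Hb^k_p(X)_K$, is constant on each interval of non-exceptional exponents $p>2$.
\end{itemize}
\end{cor}

\begin{proof}
The upper bound in (a) is the codimension of the closed orbits.
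In (b), the sheaf $\mathcal H^k_{Z_p}(\OO_\BB)$ is non-zero at the generic point of the component.
By Thm.~\ref{thm:std}(a), its space of sections is non-zero and equals $H^k_{Z_p}(\BB,\OO_\BB)$.
For (c), note that $\Delta$ is the Casimir operator up to sign, so it kills the image of $\PP$.
Finally, by Prop.~\ref{prop:orbits}, $O\subset Z_p$ if and only if $I_O\in\MM_p$.
Since the $e_j(I_O)$ are integers, (d) follows from Thm.~\ref{thm:exp}(b).
\end{proof}

\section{Unreduced cohomology and Gromov's questions}\label{sect:Gromov}
We now return to \Lev{2}.
The functions of \Lev{3} are the kernels of invariant operators, so exactness in \Lev{3} produces homotopies which act on all forms.

For $q\leq p$, the operator $S$ maps $L^q$ into $L^q\cap L^p$. It thus induces a natural map $H^k_q(X)\to H^k_p(X)$.

\begin{thm}[Low degrees in \Lev{2}]\label{thm:low}
Let $p>2$ be non-exceptional, $c:=\codim Z_p$, and let $q\in[p',p]$ be arbitrary.
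\begin{itemize}
\item[(a)] $H^k_q(X)=0$ for $k<c$.
\item[(b)] $H^c_q(X)$ is Hausdorff, and $H^c_q(X)\to H^c_{q_1}(X)$ is injective for $q\leq q_1\leq p$.
\item[(c)] If $q>2$, then $H^c_q(X)_K\cong H^c_{Z_q}(\BB,\OO_\BB)$.
\end{itemize}
In particular, $\codim Z_p$ is the lowest degree in which $H^*_p(X)$ does not vanish.
\end{thm}

\begin{proof}
By Cor.~\ref{cor:degrees}(d), there is a non-exceptional $s>p$ with $Z_s=Z_p$.
By Thm.~\ref{thm:main} and Prop.~\ref{prop:finite}, the complex $\LL^\bullet_{s'}$ is exact in the degrees $>n-c$.
Applying the Hodge star, we see that
\begin{equation}\label{eq:exact}
(\LL^\bullet_{s'},d^*)\ \text{ is exact in the degrees }k<c.
\end{equation}

To $\kappa\in\Hom_K(\Lambda^b\pp,\LL^a_{s'})$ we associate the invariant operator from $a$-forms to $b$-forms given by
$$(B_\kappa\omega)(g)(v):=\int_X\langle\omega,l_g\kappa(v)\rangle,\qquad v\in\Lambda^b\pp.$$
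The pointwise norm of $\kappa$ is a $K$-invariant function in $L^{s'}(X)$.
By \eqref{eq:phi} and Herz's estimate, $B_\kappa$ is bounded on $L^q$.
The class of these operators contains $S$.
It is stable under $B\mapsto dB$, because $\LL_{s'}$ is stable under left derivatives.
Moreover, $B_\kappa d=B_{d^*\kappa}$.

We construct operators $B_k$ of this class, from $(k+1)$-forms to $k$-forms, such that
$$S=dB_{k-1}+B_kd\qquad\text{on $k$-forms, for } k<c.$$
Put $B_k:=0$ for $k<0$.
Let $0\leq k<c$, and suppose that the operators up to $B_{k-1}$ have been found.
Write $S-dB_{k-1}=B_\kappa$. Then
$$B_\kappa d=d(S-B_{k-1}d)=ddB_{k-2}=0,$$
so $d^*\kappa=0$.
By \eqref{eq:exact} and complete reducibility under $K$, we have $\kappa=d^*\kappa'$ with $\kappa'$ equivariant.
We take $B_k:=B_{\kappa'}$.

With $R:=B+T$, we obtain
\begin{equation}\label{eq:homotopy}
1=dR+Rd\qquad\text{in the degrees }k<c.
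\end{equation}
This holds for compactly supported smooth forms, and by density for all $\omega$ with $\omega,d\omega\in L^q$.
It proves (a).
It also shows that a $c$-form $\omega\in L^q$ is exact if and only if $\omega=dR\omega$.
This condition is closed in $L^q$, and it does not depend on $q$. Hence (b) holds.

For (c), we use (b) and Thm.~\ref{thm:main} to embed
$$V:=H^c_q(X)_K\hookrightarrow H^c_p(X)_K=\ker(\partial|_{C^c_p}).$$
Thus $V\in\MM$, and $V\in\MM_q$ by Lem.~\ref{lem:Herz}.
By Prop.~\ref{prop:orbits}(b), applied to $q$, the image of $V$ lies in $\ker(\partial|_{C^c_q})$.
Conversely, $\PP$ maps this kernel to closed $L^q$-forms, so it is contained in the image of $V$.
Since $C^{c-1}_q=0$, the kernel equals $H^c_{Z_q}(\BB,\OO_\BB)$.
\end{proof}

\begin{lem}\label{lem:rank}
If $\eps(O)<1$, then $c(O)\geq r$.
\end{lem}

\begin{proof}
Let $\bb_0$ be a Borel subalgebra contained in the complexification of the standard minimal parabolic subalgebra.
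It lies in the open orbit.
Each of its simple roots restricts on $\aL$ to zero or to one of the $\alpha_i$.
Each simple root defines a fibration of $\BB$ by projective lines.
For every non-open orbit, the saturation under one of these fibrations contains an orbit of dimension one higher \cite{RS}.
So $O$ is joined to the open orbit by a sequence of $c(O)$ simple roots.

Suppose that none of them restricts to $\alpha_j$.
Then $O$ and the open orbit have the same image in $G_\C/Q_{j,\C}$, so there is $\bb\in O$ with $\bb\subset\qq_{j,\C}$.
Choose the $\theta$-stable Cartan subalgebra inside $\bb\cap\lL_{j,\C}$.
It contains $E_j$, and $\rho_\bb(E_j)=\rho(E_j)$.
We can move $\frac12(\rho_\bb-\theta\rho_\bb)$ into $\aL$ by an element of $K_{j,\C}$, which fixes $E_j$.
Hence a Weyl conjugate of $\nu_O$ takes the value $\rho(E_j)$ on $E_j$, and $\eps(O)\geq1$.
So if $\eps(O)<1$, each of $\alpha_1,\dots,\alpha_r$ occurs in the sequence.
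\end{proof}

We define
$$p_X:=\inf\Big\{\frac{2}{1-\eps(O)}\;\Big|\;c(O)=r,\ \eps(O)<1\Big\}\geq2.$$

\begin{thm}[Gromov's questions]\label{thm:Gromov}
Let $1<p<\infty$ be arbitrary.
\begin{itemize}
\item[(a)] $H^k_p(X)=0$ for $k<r$.
\item[(b)] $H^r_p(X)$ is Hausdorff.
\item[(c)] If $X$ is not a product of hyperbolic planes, then $H^r_p(X)\neq0$ if and only if $p>p_X$.
If it is such a product, then $H^r_p(X)\neq0$ for all $p$.
\end{itemize}
\end{thm}

\begin{proof}
We apply Thm.~\ref{thm:low} to a non-exceptional exponent larger than $p$ and $p'$.
By Lem.~\ref{lem:rank}, we have $c\geq r$. This gives (a) and (b).
For $p>2$, it also gives $H^r_p(X)_K\cong H^r_{Z_p}(\BB,\OO_\BB)$, both sides being zero if $c>r$.
As in Cor.~\ref{cor:degrees}, this module is non-zero exactly if $Z_p$ contains an orbit of codimension $r$, i.e.\ if $p>p_X$.

For $p\leq2$, the space $H^r_p(X)$ embeds into $H^r_2(X)=\Hb^r_2(X)$.
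By \cite{Borel}, the latter vanishes unless $n=2r$, which means that $X$ is a product of hyperbolic planes.
In that case, $X$ is a polydisc.
The form $dz_1\wedge\dots\wedge dz_r$ is closed and lies in $L^p$ for all $p>1$.
It pairs non-trivially with its complex conjugate, so its class is non-zero.
\end{proof}

\noindent
In these terms, the non-vanishing theorem of Bourdon and R\'emy \cite{BR2} says that $p_X<\infty$.

\begin{req}\label{req:open}
Two points are not settled here.
For the finitely many exceptional $p$, we only obtain what Thms.~\ref{thm:low} and~\ref{thm:Gromov} give.
For non-exceptional $p$, the proof of Prop.~\ref{prop:finite} shows that $d$ has closed range on each $K$-type, but it gives no bound which is uniform in the $K$-type.
So we do not claim that $H^k_p(X)=\Hb^k_p(X)$ beyond the degrees covered by Thm.~\ref{thm:low}.
\end{req}

\section{The cases $G=\Sp(m,1)$ and $G=\SL(m,\R)$}\label{sect:ex}
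In real rank one, $\eps(O)=\|\nu_O\|/\|\rho\|$.
So $C^\bullet_p$ consists of those $I_O$ whose minimal $K$-types are longer than a bound depending on $p$.

\begin{exmp}
For $\SL(2,\R)$ and $\SL(2,\C)$, the complex $C^\bullet$ has two terms.
In the notation of \cite{OP}, it is the $K$-finite part of
$$H^{+,-\frac12}_\infty\longrightarrow D_{-1}\oplus D_1\qquad\text{and}\qquad H^{0,-2}_\infty\longrightarrow H^{2,0}_\infty,$$
respectively.
These are the map onto the discrete series and the Zelobenko operator.
For $p>2$, only the second term belongs to $C^\bullet_p$, and it is the Harish-Chandra module of $H^1_p(X)$.
\end{exmp}

\subsection*{The case $G=\Sp(m,1)$}
On a real hyperbolic space, $\Hb^k_p(X)$ is non-zero for at most one $k$ \cite{Pansu2}.
This fails for the quaternionic hyperbolic spaces with $m\geq3$. Here $h_1=4m+2$.

\begin{prop}
Let $G=\Sp(m,1)$, $m\geq2$, and let $s$ be an integer with $s-1<(4m+2)/p<s$.
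\begin{itemize}
\item[(a)] If $s\leq m$, then $\Hb^k_p(X)\neq0$ if and only if $k=s$.
\item[(b)] If $m+1\leq s\leq2m-2$, then $\Hb^k_p(X)\neq0$ if and only if $k\in\{s-1,s\}$.
\end{itemize}
\end{prop}

\begin{proof}
We use the description of the orbits in \cite{Collingwood}.
The closed ones have codimension $2m$.
The others correspond to the pairs of integers $(a,b)$ with $0<|b|<a\leq m+1$, and $\nu_O(E_1)=a+b$.
Put $e:=2m+1-a-b$, so that $O\subset Z_p$ if and only if $e\geq s$.
For $b>0$, we have $c(O)=e$, and $e$ takes all values from $0$ to $2m-2$.
For $b<0$, we have $c(O)=e-1$, and $e$ takes all values from $m+1$ to $2m$.

Thus $C^k_p=C^k$ for $k\geq s$, and there is no cohomology above degree $s$.
Furthermore, $\codim Z_p=s$ in (a) and $\codim Z_p=s-1$ in (b).
By Prop.~\ref{prop:orbits}(c), the orbits with $e=s$ are open in $Z_p$.
Now apply Cor.~\ref{cor:degrees}.
\end{proof}

\subsection*{The case $G=\SL(m,\R)$}
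Here $r=m-1$, $h_j=j(m-j)$ and $\rho=(\rho_1,\dots,\rho_m)$ with $\rho_i=\frac{m+1}2-i$.
By \cite{RS}, there is a map from the orbits onto the involutions $w$ of the symmetric group $S_m$, which sends the open orbit to $1$.
Descending along the $i$-th simple root replaces $w$ by $s_iws_i$, or by $ws_i$ if $w$ commutes with $s_i=(i\;\,i+1)$.
The element $\nu_O$ is the dominant rearrangement of $\frac12(\rho+w\rho)$, up to $-w_0$.

\begin{thm}
Let $G=\SL(m,\R)$ with $m\geq3$, and let $1<p<\infty$. Then $H^{m-1}_p(X)\neq0$ if and only if $p>m-1$.
\end{thm}

\begin{proof}
By Thm.~\ref{thm:Gromov}, we have to show that $p_X=m-1$. Note that
$$\frac2{1-\eps(O)}=\max_j\frac{h_j}{(\rho-\nu_O)(E_j)}\qquad\text{if }\eps(O)<1.$$
Descending along $s_1,\dots,s_{m-1}$ in this order, we reach an orbit of codimension $m-1$ with $w=(1\;m)$.
For this orbit, $(\rho-\nu_O)(E_j)=\min\{j,m-j,\frac{m-1}2\}$.
The maximum above is then attained at $j=1$ and equals $m-1$. Hence $p_X\leq m-1$.

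Conversely, let $c(O)=m-1$ and $\eps(O)<1$.
By the proof of Lem.~\ref{lem:rank}, $O$ is reached from the open orbit by using each $s_i$ exactly once.
We claim that $w(2)=2$ or $w(1)=3$.
\begin{itemize}
\item[-] Suppose that $s_2$ is used before $s_1$.
Just before $s_1$, the involution fixes $1$ and moves $2$.
Afterwards it fixes $2$, and the remaining steps do not change this.
\item[-] Suppose that $s_1$ is used before $s_2$.
Then $s_2$ turns the cycle $(1\;2)$ into $(1\;3)$.
If $s_3$ is not used later, this cycle remains.
If $s_3$ is used later, then $3$ was a fixed point before $s_2$, so $2$ is a fixed point from then on.
\end{itemize}
In both cases, $\frac12(\rho+w\rho)$ has an entry equal to $\rho_1-1$.
So $(\rho-\nu_O)(E_j)\leq1$ for $j=1$ or $j=m-1$, and $2/(1-\eps(O))\geq m-1$.
\end{proof}

\begin{exmp}
For $G=\SL(3,\R)$, the only exceptional exponent is $2$.
For every $p>2$, the set $Z_p$ is the closed orbit, which has codimension $2$.
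Hence the reduced $L^p$-cohomology is an irreducible representation, placed in degree $2$ for $p>2$ and in degree $3$ for $p<2$.
\end{exmp}

\begin{thebibliography}{99}\small
\bibitem{BS} U. Bader and R. Sauer, \emph{Higher Kazhdan property and unitary cohomology of arithmetic groups}, preprint (2023).
\bibitem{BB} A. Beilinson and J. Bernstein, \emph{Localisation de $\g$-modules}, C. R. Acad. Sci. Paris 292 (1981).
\bibitem{Borel} A. Borel, \emph{The $L^2$-cohomology of negatively curved Riemannian symmetric spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math. 10 (1985).
\bibitem{BC} A. Borel and W. Casselman, \emph{$L^2$-cohomology of locally symmetric manifolds of finite volume}, Duke Math. J. 50 (1983).
\bibitem{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.
\bibitem{BR1} M. Bourdon and B. R\'emy, \emph{Quasi-isometric invariance of continuous group $L^p$-cohomology, and first applications to vanishings}, Ann. H. Lebesgue 3 (2020).
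\bibitem{BR2} M. Bourdon and B. R\'emy, \emph{Non-vanishing for group $L^p$-cohomology of solvable and semisimple Lie groups}, J. \'Ec. polytech. Math. 10 (2023).
\bibitem{BR3} M. Bourdon and B. R\'emy, \emph{De Rham $L^p$-cohomology for higher rank spaces and groups: critical exponents and rigidity}, preprint.
\bibitem{CHJ} A. \v{C}ap, C. Harrach and P. Julg, \emph{A Poisson transform adapted to the Rumin complex}, J. Topol. Anal. 14 (2022).
\bibitem{CM} W. Casselman and D. Mili\v{c}i\'c, \emph{Asymptotic behavior of matrix coefficients of admissible representations}, Duke Math. J. 49 (1982).
\bibitem{CO} W. Casselman and M. S. Osborne, \emph{The $\nn$-cohomology of representations with an infinitesimal character}, Compositio Math. 31 (1975).
\bibitem{Chang} J.-T. Chang, \emph{Special $K$-types, tempered characters and the Beilinson-Bernstein realization}, Duke Math. J. 56 (1988).
\bibitem{Collingwood} D. H. Collingwood, \emph{Representations of rank one Lie groups}, Pitman, 1985.
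\bibitem{CT} Y. Cornulier and R. Tessera, \emph{Contracting automorphisms and $L^p$-cohomology in degree one}, Ark. Mat. 49 (2011).
\bibitem{Delorme} P. Delorme, \emph{Sur le th\'eor\`eme de Paley-Wiener d'Arthur}, Ann. of Math. 162 (2005).
\bibitem{Franke} J. Franke, \emph{Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).
\bibitem{Gaillard} P.-Y. Gaillard, \emph{Transformation de Poisson de formes diff\'erentielles. Le cas de l'espace hyperbolique}, Comment. Math. Helv. 61 (1986).
\bibitem{GT} V. Gol'dshtein and M. Troyanov, \emph{A short proof of the H\"older-Poincar\'e duality for $L_p$-cohomology}, Rend. Semin. Mat. Univ. Padova 124 (2010).
\bibitem{Gromov} M. Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, 1993.
\bibitem{Hartshorne} R. Hartshorne, \emph{Cohomological dimension of algebraic varieties}, Ann. of Math. 88 (1968).
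\bibitem{HMSW} H. Hecht, D. Mili\v{c}i\'c, W. Schmid and J. A. Wolf, \emph{Localization and standard modules for real semisimple Lie groups I: The duality theorem}, Invent. Math. 90 (1987).
\bibitem{HS} H. Hecht and W. Schmid, \emph{Characters, asymptotics and $\nn$-homology of Harish-Chandra modules}, Acta Math. 151 (1983).
\bibitem{Herz} C. Herz, \emph{Sur le ph\'enom\`ene de Kunze-Stein}, C. R. Acad. Sci. Paris 271 (1970).
\bibitem{Johnson} J. F. Johnson, \emph{Lie algebra cohomology and the resolution of certain Harish-Chandra modules}, Math. Ann. 267 (1984).
\bibitem{Kempf} G. Kempf, \emph{The Grothendieck-Cousin complex of an induced representation}, Adv. Math. 29 (1978).
\bibitem{KV} A. W. Knapp and D. A. Vogan, \emph{Cohomological induction and unitary representations}, Princeton Univ. Press, 1995.
\bibitem{LN} A. L\'opez Neumann, \emph{Vanishing of the second $L^p$-cohomology group for most semisimple groups of rank at least 3}, preprint (2023).
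\bibitem{Milicic} D. Mili\v{c}i\'c, \emph{Asymptotic behavior of matrix coefficients of the discrete series}, Duke Math. J. 44 (1977).
\bibitem{OP} M. Olbrich and G. Palmirotta, \emph{Delorme's intertwining conditions for sections of homogeneous vector bundles on two and three dimensional hyperbolic spaces}, arXiv preprint (2022).
\bibitem{Pansu1} P. Pansu, \emph{Cohomologie $L^p$ en degr\'e 1 des espaces homog\`enes}, Potential Anal. 27 (2007).
\bibitem{Pansu2} P. Pansu, \emph{Cohomologie $L^p$ et pincement}, Comment. Math. Helv. 83 (2008).
\bibitem{RS} R. W. Richardson and T. A. Springer, \emph{The Bruhat order on symmetric varieties}, Geom. Dedicata 35 (1990).
\bibitem{Schwartz} L. Schwartz, \emph{Homomorphismes et applications compl\`etement continues}, C. R. Acad. Sci. Paris 236 (1953).
\bibitem{Vogan} D. A. Vogan, \emph{Representations of real reductive Lie groups}, Birkh\"auser, 1981.
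\end{thebibliography}

\end{document}
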